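\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[title]{appendix}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\Ma}{\mathbf{M}}
\newcommand{\sn}{\mathsf{s}}
\newcommand{\cs}{\mathsf{c}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Fill}{Fill}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Div}{div}

\title{Sharp isoperimetric inequalities in arbitrary codimension on weighted Riemannian manifolds and their rigidity}
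\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We extend the isoperimetric inequalities of L\'evy--Gromov, Bakry--Ledoux and Milman from boundaries of sets to cycles of any codimension $k$. On a weighted Riemannian manifold of total measure one, with $\Ric_N\ge K>0$ and the matching bound on an intermediate weighted Ricci curvature, every cycle of mass below a sharp threshold bounds a chain no heavier than a half-space of the model. The profile depends only on $K$, $N$ and $k$. For $N<1$ and $N=\infty$ we determine all cases of equality. The manifold is then covered by a warped product $\mathbb{H}^k\times_{\cosh}\widetilde\Sigma$, respectively by a product with the $k$-dimensional Gaussian space. The cycle is a fiber, and its unique minimal filling is a half-space.
\end{abstract}

\section{Introduction}

A positive lower Ricci curvature bound forces a set of given measure to have a large boundary. The sharp form of this principle is the L\'evy--Gromov inequality \cite{Gr1}. On a weighted Riemannian manifold $(M,g,m)$ the appropriate hypothesis is $\Ric_N\ge K>0$, where $N$ is the effective dimension. The sharp inequality is due to Bayle \cite{Ba} for $N\in(n,\infty)$, to Bakry--Ledoux \cite{BL} for $N=\infty$, and to Milman \cite{Mi} for $N<1$.

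The cases of equality have also been studied. One finds a spherical suspension for $N\in[n,\infty)$ (Cavalletti--Mondino \cite{CM}) and a product with the Gaussian line for $N=\infty$ (Morgan \cite[Theorem 18.7]{Mo}). For $N<-1$, Mai \cite{Mai} used Klartag's needle decomposition \cite{Kl} to obtain a warped product $\R\times_{\cosh}\Sigma$, in which the minimizers are half-spaces.

All these theorems concern codimension one. In codimension $k$, the isoperimetric problem asks for the least mass of a chain bounded by a given $(n-k)$-dimensional cycle. In Euclidean space an inequality of this type was found by Federer--Fleming \cite{FF}, and the sharp one by Almgren \cite{Al}; see \cite{Gr2,Sc,Br} for some later developments. To our knowledge, the sharp comparison theorem for weighted manifolds of positive curvature has been missing. A typical needle does not meet a cycle of codimension $k\ge2$, so the needle decomposition is not available for this problem.

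In this paper we prove the comparison theorem and its rigidity in every codimension. We assume $\Ric_N\ge K$ together with the corresponding bound for sums of $n-k$ sectional curvatures (Definition \ref{df:Ck}). The two bounds coincide for $k=1$, and already for $k=2$ the second cannot be omitted (Remark \ref{rm:CP}). Normalize $m(M)=1$, and let $P(t)$ be
\[
\cos^{N-k}\Big(\sqrt{\tfrac{K}{N-1}}\,t\Big),\qquad e^{-Kt^2/2},\qquad \cosh^{N-k}\Big(\sqrt{\tfrac{K}{1-N}}\,t\Big)
\]
for $N\in[n,\infty)$, $N=\infty$ and $N<1$ respectively, scaled to be a radial probability density on the $k$-dimensional hemisphere, Euclidean space or hyperbolic space. Our first main result (Theorem \ref{th:main}) is that
\begin{center}
\emph{a cycle of codimension $k$ and weighted mass $P(a)$, $a>0$,\\
bounds a chain of weighted mass at most $\int_{t>a}P(t)\,dt$.}
\end{center}
This is sharp in all dimensions and codimensions for $N=n$, $N=\infty$ and $N<1$. It applies in particular to every uniformly log-concave measure on $\R^n$, and it shows that mass minimizing submanifolds inherit an inequality of L\'evy--Gromov type (Corollary \ref{co:min}). Our second main result (Theorem \ref{th:rigid}) is that, for $N<1$ or $N=\infty$, equality for a single cycle splits off a whole $k$-dimensional hyperbolic or Gaussian space. The case $k=1$ gives back the inequalities above and the model spaces of Morgan and Mai.

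The strategy is Almgren's \cite{Al}: an extremal cycle has bounded mean curvature, and bounded mean curvature forces large mass. We obtain the extremal cycle from a penalized and localized problem, which takes care of noncompactness and of homology at once. As in Gromov's proof \cite{Gr1}, the mass bound comes from an estimate of Heintze--Karcher type \cite{HK}. Related estimates for smooth submanifolds under intermediate or weighted curvature bounds appear in \cite{Ch,KWY,PY,LW,KLR}. In particular, Kwong--Lee--Ricci \cite{KLR} prove unweighted Jacobian estimates whose curvature hypothesis does not involve the codimension. The passage to singular cycles rests on Menne's theorem \cite{Me} and on a property of normal bundles that goes back to Almgren and Santilli \cite{Sa}.

Section 2 introduces the curvature condition, the model profile and the tools from geometric measure theory. The inequality is proved in Section 3, starting from an estimate along a single geodesic. Section 4 is devoted to sharpness and rigidity. The appendix contains the proof of a lemma on nearest points.

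\section{Preliminaries}

\subsection{Weighted Riemannian manifolds}

Throughout, $(M,g)$ is a complete connected Riemannian manifold of dimension $n\ge2$ without boundary, and $m=e^{-\psi}\vol_g$ with $\psi\in C^\infty(M)$. We fix
\[
K>0,\qquad N\in(-\infty,1)\cup[n,\infty],\qquad 1\le k\le n-1,\qquad d:=n-k.
\]
If $N=\infty$, a fraction with $N$ in the denominator is read as $0$. If $N=n$, we require $\psi$ to be constant and omit the terms with denominator $N-n$. Put
\[
\kappa:=\frac{K}{N-1},\qquad K_k:=K-(k-1)\kappa>0 .
\]
Thus $K_k=(N-k)\kappa$ for finite $N$.

\begin{definition}[Intermediate weighted Ricci curvature]\label{df:Ck}
For a unit vector $v\in T_xM$ and a subspace $E\subset v^\perp$ with orthonormal basis $\{e_i\}$, set
\[
\Ric_N(v,E):=\sum_i\sec(v,e_i)+\Hess\psi(v,v)-\frac{\langle\nabla\psi,v\rangle^2}{N-n}.
\]
The usual weighted Ricci curvature is $\Ric_N(v)=\Ric_N(v,v^\perp)$. We say that $(M,g,m)$ satisfies $\mathrm{C}_k(K,N)$ if
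\[
\Ric_N(v)\ge K\quad\text{and}\quad \Ric_N(v,E)\ge K_k
\]
for all unit vectors $v$ and all $E\subset v^\perp$ of dimension $d$.
\end{definition}

The condition $\mathrm{C}_1(K,N)$ is just $\Ric_N\ge K$.

\begin{example}\label{ex:Ck}
(a) Euclidean space with $\Hess\psi\ge K$ satisfies $\mathrm{C}_k(K,\infty)$ for all $k$. More generally, if $\Ric_\infty\ge K$ and $\sec\le\Lambda$ with $0\le(k-1)\Lambda<K$, then $\mathrm{C}_k(K-(k-1)\Lambda,\infty)$ holds.

(b) For $N=n$ the second bound implies the first by averaging. So $\mathrm{C}_k(K,n)$ says that the $d$-th intermediate Ricci curvature is at least $d\kappa$.

(c) Let $N<1$, let $\mathbb{H}^n$ have curvature $\kappa<0$, and put $u=\cosh(\sqrt{-\kappa}\,\dist(x_0,\cdot))$. The measure $u^{N-n}\vol_g$ is finite. Since $\Hess u=-\kappa u\,g$, the two terms involving $\psi$ add up to $(N-n)\kappa$. Hence $\mathrm{C}_k(K,N)$ holds, with equality, for all $k$.
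\end{example}

\subsection{Isoperimetric inequalities for cycles}

We use coefficients in $\mathbb{Z}$ or in $\mathbb{Z}_2$. A \emph{chain} is a locally integral current, or its analogue modulo $2$, and a \emph{cycle} is a chain without boundary. Supports need not be compact. If $\|T\|$ is the mass measure of $T$, we write
\[
m_T:=e^{-\psi}\|T\|,\qquad \Ma(T):=m_T(M),\qquad \Fill(Z):=\inf\{\Ma(T)\mid\partial T=Z\}.
\]
We need two standard facts (see \cite[\S4.1.9, 4.2.17, 4.2.26]{Fe} and \cite[\S26, 27, 31]{Si}).
\begin{enumerate}[(F1)]
\item A sequence of chains with locally bounded masses and boundary masses has a subsequence converging to a chain in the local flat topology. The mass $\Ma$ is lower semicontinuous. For cycles, $Z_i\to Z$ means that on each bounded open set $Z_i-Z=R_i+\partial W_i$, where the masses of $R_i$ and $W_i$ in that set tend to $0$.
\item If $\varphi_t$ is the flow of a compactly supported smooth vector field $X$ and $Z$ is a cycle, then $\varphi_{t\#}Z-Z=\partial W_t$ with $\Ma(W_t)\le|t|\int|X|\,dm_Z+o(t)$.
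\end{enumerate}

Next we describe the model. Let $\sn$ solve $\sn''+\kappa\sn=0$ with $\sn(0)=0$, $\sn'(0)=1$, and let $\cs:=\sn'$. Put $L:=\pi/(2\sqrt\kappa)$ if $\kappa>0$ and $L:=\infty$ otherwise. Let $\MM^k$ be the open ball of radius $L$ about a point $o$ in the $k$-dimensional space form of curvature $\kappa$ (an interval if $k=1$), and let $\rho:=\dist(o,\cdot)$. For $a\in[0,L)$ define
\[
P(a):=\begin{cases} C\,\cs(a)^{N-k} & (N\ne\infty),\\ C\,e^{-Ka^2/2}&(N=\infty),\end{cases}
\qquad F(a):=\int_a^LP(t)\,dt,
\]
where $C$ is determined by $\int_{\MM^k}P(\rho)\,d\vol=1$. Both functions decrease strictly to $0$. The function
\[
\lambda(a):=-\frac{P'(a)}{P(a)}=K_k\frac{\sn(a)}{\cs(a)}
\]
increases strictly from $\lambda(0)=0$. The \emph{model filling profile} is $\Psi_0:=F\circ P^{-1}$, extended continuously by $\Psi_0(0)=0$. It satisfies
\begin{equation}\label{eq:Psi}
\Psi_0'(P(a))=\frac1{\lambda(a)}\qquad(0<a<L).
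\end{equation}
For $k=1$, the inverse of $\Psi_0$ is the classical model profile $I_{(K,N,\infty)}$ on $[0,1/2]$. In general, with $\Theta:=2F(0)$, we have
\begin{equation}\label{eq:profile}
P(a)=\Theta\, I_{(K_k,N-k+1,\infty)}\big(F(a)/\Theta\big).
\end{equation}

\subsection{Varifolds of bounded mean curvature}

For an integral $d$-varifold $V$ in $M$, define $m_V$ and $\Ma(V)$ as for chains. The first variation of the weighted mass along a compactly supported vector field $X$ is
\[
\delta\Ma(X)=\int\big(\Div_VX-\langle\nabla\psi,X\rangle\big)\,dm_V .
\]
If $|\delta\Ma(X)|\le\lambda\int|X|\,dm_V$ for all $X$, then $\delta\Ma(X)=-\int\langle H,X\rangle\,dm_V$ with $|H|\le\lambda$. We call $H$ the \emph{weighted mean curvature}. In this case the ordinary mean curvature vector $H_V=H-(\nabla\psi)^\perp$ is locally bounded. By the monotonicity formula, the density is at least $1$ at every point of $S:=\operatorname{supp}\|V\|$ (\cite[\S17]{Si}). Hence
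\begin{equation}\label{eq:density}
\|V\|=\theta\,\cH^d|_S,\qquad\theta\ge1 .
\end{equation}

\begin{theorem}[Menne]\label{th:menne}
Let $V$ be an integral $d$-varifold with locally bounded mean curvature and support $S$. There are countably many $d$-dimensional $C^2$-submanifolds $\Sigma_i\subset M$ and disjoint Borel sets $S_i\subset S\cap\Sigma_i$ such that $\cH^d(S\setminus\bigcup_iS_i)=0$ and, on $S_i$, the tangent plane and the mean curvature vector of $V$ agree with those of $\Sigma_i$.
\end{theorem}

In Euclidean space this is \cite[Theorem 4.8]{Me}. The Riemannian case follows from a local isometric embedding, under which the mean curvature stays locally bounded. The Euclidean submanifolds are moved into $M$ by the nearest point projection, which does not change their $2$-jets at density points of their intersection with $S$. After discarding null sets, we may and do assume that each point of $S_i$ is a density point of $S_i$ in $\Sigma_i$.

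The remaining points of $S$ are handled by the next lemma, proved in the appendix.

\begin{lemma}\label{lem:null}
Let $V$ and $S$ be as in Theorem \ref{th:menne}, and let $A\subset S$ satisfy $\cH^d(A)=0$. Then the points of $M$ having a nearest point in $S$ that belongs to $A$ form an $m$-negligible set.
\end{lemma}

\section{Isoperimetric inequality in arbitrary codimension}

In this section $(M,g,m)$ satisfies $\mathrm{C}_k(K,N)$. We begin with the analysis along one geodesic.

Let $\Sigma$ be a $d$-dimensional $C^2$-submanifold, $p\in\Sigma$, and let $H=H_\Sigma+(\nabla\psi)^\perp$ be its weighted mean curvature at $p$. Suppose that $|H|=\lambda(a)$ for some $a\in[0,L)$. For a unit normal vector $\nu$ at $p$, put $\gamma(t):=\exp_p(t\nu)$, and let $E_t$ be the parallel translate of $T_p\Sigma$ along $\gamma$. Let $J(t)$ be the matrix of the $\Sigma$-Jacobi fields orthogonal to $\gamma$ in a parallel frame, normalized by $\det J\sim t^{k-1}$ as $t\to0$. We set
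\[
U:=J'J^{-1},\qquad j_\nu(t):=e^{\psi(p)-\psi(\gamma(t))}\det J(t).
\]
The model quantities are $\ell(t):=\cs(t)-\langle H,\nu\rangle\,\sn(t)/(N-k)$ and
\[
w_\nu(t):=\begin{cases}\ell(t)^{N-k}&(N\neq\infty),\\ e^{-\langle H,\nu\rangle t-Kt^2/2}&(N=\infty).\end{cases}
\]

To interpret them, take $y_0\in\MM^k$ with $\rho(y_0)=a$, and identify the normal space at $p$ with $T_{y_0}\MM^k$ so that $H$ points away from $o$. For $y=\exp_{y_0}(t\nu)$, the law of cosines gives
\begin{equation}\label{eq:cos}
\ell(t)=\frac{\cs(\rho(y))}{\cs(a)},\qquad w_\nu(t)=\frac{P(\rho(y))}{P(a)}.
\end{equation}
Let $t_\nu$ be the first positive zero of $\ell$. It is the time at which $y$ leaves $\MM^k$, and $t_\nu=\infty$ if $\kappa\le0$. Polar coordinates about $y_0$ now yield
\begin{equation}\label{eq:model}
\int_{\mathbb{S}^{k-1}}\int_0^{t_\nu}w_\nu(t)\,\sn(t)^{k-1}\,dt\,d\nu=\frac1{P(a)}.
\end{equation}

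\begin{lemma}[$1$-dimensional estimate]\label{lem:1dim}
If $\Sigma$ has no focal point on $\gamma((0,\tau))$, then $\tau\le t_\nu$ and $j_\nu\le w_\nu\sn^{k-1}$ on $(0,\tau)$. If equality holds on $(0,\tau)$, then along $\gamma$
\begin{equation}\label{eq:eqcase}
\begin{gathered}
U=\frac{\ell'}{\ell}\ \text{ on }E_t,\qquad U=\frac{\cs}{\sn}\ \text{ on }E_t^\perp\cap\dot\gamma^\perp,\\
\Ric_N(\dot\gamma)=K,\qquad\Ric_N(\dot\gamma,E_t)=K_k,
\end{gathered}
\end{equation}
and, if $N\ne n$, also $\ell'/\ell=(\psi\circ\gamma)'/(n-N)$.
\end{lemma}

\begin{proof}
We use the elementary inequality
\begin{equation}\label{eq:CS}
\frac{x_1^2}{q_1}+\frac{x_2^2}{q_2}-\frac{(x_1+x_2)^2}{q_1+q_2}=\frac{(q_2x_1-q_1x_2)^2}{q_1q_2(q_1+q_2)}\ge0,
\end{equation}
valid when $q_1q_2(q_1+q_2)>0$. For $q_1>0$ and $q_2=\infty$ it reads $x_1^2/q_1\ge0$.

Write $\psi'=(\psi\circ\gamma)'$, and put
\[
\alpha:=\tr_{E_t}U-\psi',\qquad\beta:=\tr U-\psi'=(\log j_\nu)'.
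\]
The operator $U$ is symmetric and solves the Riccati equation $U'+U^2+R(\cdot,\dot\gamma)\dot\gamma=0$. As $t\to0$, we have $\alpha=-\langle H,\nu\rangle+O(t)$ and $\beta-\alpha=(k-1)/t+O(t)$. Take the trace over $E_t$, and apply \eqref{eq:CS} with $(q_1,q_2)=(d,N-n)$ if $N\ne n$. This gives
\begin{equation}\label{eq:alpha}
\alpha'\le-K_k-\frac{(\tr_{E_t}U)^2}{d}-\frac{(\psi')^2}{N-n}\le-K_k-\frac{\alpha^2}{N-k}.
\end{equation}
The function $\bar\alpha:=(\log w_\nu)'$ solves the corresponding equation with the same initial value. Hence $x:=\alpha-\bar\alpha\le0$. If $t_\nu<\infty$, then $\bar\alpha\to-\infty$ at $t_\nu$, so $\tau\le t_\nu$. For $k=1$ we have $\alpha=\beta$, and the inequality follows by integration.

Let $k\ge2$. The full trace of the Riccati equation gives in the same way
\begin{equation}\label{eq:beta}
\beta'\le-K-\frac{\alpha^2}{N-k}-\frac{(\beta-\alpha)^2}{k-1}.
\end{equation}
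The pair $\bar\alpha$, $\bar\beta:=\bar\alpha+(k-1)\cs/\sn$ satisfies \eqref{eq:beta} with equality. Put $y:=\beta-\bar\beta$, and note that
\[
\frac{\cs}{\sn}-\frac{\bar\alpha}{N-k}=\frac{\cs}{\sn}-\frac{\ell'}{\ell}=\frac1{\sn\ell}>0.
\]
Subtracting, and using \eqref{eq:CS} with $(q_1,q_2)=(k-1,N-k)$, we obtain
\begin{equation}\label{eq:y}
\begin{split}
y'&\le-\frac{2\cs}{\sn}\,y+\frac{2x}{\sn\ell}-\frac{x^2}{N-k}-\frac{(y-x)^2}{k-1}\\
&\le-\Big(\frac{2\cs}{\sn}+\frac{y}{N-1}\Big)y+\frac{2x}{\sn\ell}.
\end{split}
\end{equation}
Since $x\le0$, the function $y\,\sn^2\exp\big(\int_0^ty/(N-1)\big)$ is non-increasing. It tends to $0$ as $t\to0$, because $y=O(t)$. Thus $y\le0$, which integrates to $j_\nu\le w_\nu\sn^{k-1}$.

Suppose that equality holds. Then $x\equiv0$; this is immediate for $k=1$, and follows from \eqref{eq:y} with $y\equiv0$ for $k\ge2$. So every inequality used in \eqref{eq:alpha} and \eqref{eq:beta} is an equality. Both curvature bounds are attained, and $U$ is a multiple of the identity on each of $E_t$ and $E_t^\perp\cap\dot\gamma^\perp$. The first multiple is $\alpha/(N-k)=\ell'/\ell$, and it equals $\psi'/(n-N)$ if $N\neq n$, by the equality case of \eqref{eq:CS}. The second is $(\beta-\alpha)/(k-1)=\cs/\sn$.
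\end{proof}

Integrating over all normal geodesics gives a lower bound for the mass.

\begin{theorem}[Mass and mean curvature]\label{th:mean}
Assume $\mathrm{C}_k(K,N)$ and $m(M)=1$. Let $V\ne0$ be an integral $d$-varifold whose weighted mean curvature satisfies $|H|\le\lambda(a)$, where $a\in[0,L)$. Then $\Ma(V)\ge P(a)$.
\end{theorem}

\begin{proof}
Let $S$, $S_i$, $\Sigma_i$ be as in Theorem \ref{th:menne}, and put $r:=\dist(S,\cdot)$. For $p\in S_i$ and a unit vector $\nu\in T_pM$, set $\gamma(t)=\exp_p(t\nu)$ and
\[
\tau(p,\nu):=\sup\{t\ge0\mid r(\gamma(t))=t\}.
\]
Let $0<t<\tau(p,\nu)$. The function $\dist(\gamma(t),\cdot)$ is smooth near $p$, and its restriction to $S_i$ has a minimum at $p$. Since $p$ is a density point, its restriction to $\Sigma_i$ has zero gradient and nonnegative Hessian at $p$. Hence $\nu$ is normal to $\Sigma_i$, and the index form of $\gamma|_{[0,t]}$ with initial manifold $\Sigma_i$ is nonnegative. It follows that $\Sigma_i$ has no focal point before $\tau(p,\nu)$.

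By \eqref{eq:density} we have $m(S)=0$. By Lemma \ref{lem:null}, almost every point of $M$ is therefore of the form $\exp_p(t\nu)$, with $p\in\bigcup_iS_i$, $\nu$ normal and $0<t\le\tau(p,\nu)$. The normal exponential map of $\Sigma_i$ is of class $C^1$, so the area formula applies to it. Write $|H(p)|=\lambda(a_p)$ with $a_p\le a$. Lemma \ref{lem:1dim}, \eqref{eq:model} and \eqref{eq:density} give
\begin{equation}\label{eq:chain}
\begin{split}
1=m(M)&\le\sum_i\int_{S_i}\int_{\mathbb{S}^{k-1}}\int_0^{\tau(p,\nu)}j_\nu(t)\,dt\,d\nu\;e^{-\psi(p)}\,d\cH^d(p)\\
&\le\int_S\frac{e^{-\psi(p)}}{P(a_p)}\,d\cH^d(p)\le\frac{\Ma(V)}{P(a)}.
\end{split}
\end{equation}
This proves the theorem.
\end{proof}

We can now prove the first main theorem.

\begin{theorem}[Isoperimetric inequality]\label{th:main}
Let $K>0$, $N\in(-\infty,1)\cup[n,\infty]$ and $1\le k\le n-1$. Let $(M,g,m)$ satisfy $\mathrm{C}_k(K,N)$ and $m(M)=1$. If $Z$ is a cycle of codimension $k$, with coefficients in $\mathbb{Z}$ or $\mathbb{Z}_2$, and $\Ma(Z)=P(a)$ for some $a\in(0,L)$, then there is a chain $T$ with
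\[
\partial T=Z,\qquad\Ma(T)\le F(a).
\]
\end{theorem}

\begin{proof}
Fix $\Lambda>0$ and $\chi\in C_c(M)$ with $0\le\chi\le1$. Write $\Ma_\chi(T):=\int\chi\,dm_T$, and define for $d$-cycles $Y$
\[
G(Y):=\inf_T\big\{\Ma_\chi(T)+\Lambda\,\Ma_\chi(Y-\partial T)\big\},
\]
where $T$ runs over all $(d+1)$-chains. Then $0\le G\le\Lambda\Ma$, and for every chain $W$
\begin{equation}\label{eq:G}
|G(Y')-G(Y)|\le\Ma_\chi(W)+\Lambda\,\Ma_\chi(Y'-Y-\partial W).
\end{equation}
In particular $G$ is continuous in the local flat topology. For $\varepsilon>0$ put
\[
\Psi_\varepsilon(s):=\Psi_0(s)+\frac{\varepsilon s}{P(0)-s}\qquad(0\le s<P(0)).
\]
We claim that $G(Y)\le\Psi_\varepsilon(\Ma(Y))$ for all cycles with $\Ma(Y)<P(0)$.

Suppose instead that $G-\Psi_\varepsilon\circ\Ma$ has a positive supremum on this class. There $G\le\Lambda P(0)$, while $\Psi_\varepsilon$ blows up at $P(0)$. So the masses of a maximizing sequence stay away from $P(0)$. Since $\Psi_\varepsilon$ is continuous and increasing, (F1) provides a maximizer $Y$. It is not zero, and hence $\Ma(Y)=P(b)$ with $b\in(0,L)$.

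Let $Y_t:=\varphi_{t\#}Y$ as in (F2). Maximality and \eqref{eq:G} give
\begin{equation}\label{eq:var}
\Psi_\varepsilon(\Ma(Y_t))-\Psi_\varepsilon(\Ma(Y))\ge G(Y_t)-G(Y)\ge-|t|\int|X|\,dm_Y+o(t).
\end{equation}
Letting $t\to0$ from both sides, we find
\[
\Psi_\varepsilon'(P(b))\,|\delta\Ma(X)|\le\int|X|\,dm_Y.
\]
By \eqref{eq:Psi}, $\Psi'_\varepsilon(P(b))>1/\lambda(b)$. The integral varifold of $Y$ therefore satisfies $|H|\le\lambda(b')$ for some $b'<b$. Theorem \ref{th:mean} yields $\Ma(Y)\ge P(b')>P(b)$. This contradiction proves the claim.

Letting $\varepsilon\to0$, we get $G(Z)\le F(a)$ for every choice of $\chi$ and $\Lambda$. Take $\Lambda=i$ and cutoff functions $\chi_i$ equal to $1$ on balls exhausting $M$. There are chains $T_i$ with
\[
\Ma_{\chi_i}(T_i)+i\,\Ma_{\chi_i}(Z-\partial T_i)\le F(a)+1/i .
\]
By (F1), a subsequence converges to a chain $T$ with $\partial T=Z$ and $\Ma(T)\le F(a)$.
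\end{proof}

For $k=1$, the only fillings modulo $2$ of the boundary of a set are the set and its complement. So Theorem \ref{th:main} contains the inequalities of \cite{Gr1,Ba,BL,Mi} for $K>0$ without a diameter bound.

We call a chain $T$ \emph{minimizing} if $\Ma(T)=\Fill(\partial T)<\infty$.

\begin{corollary}\label{co:min}
Under the hypotheses of Theorem \ref{th:main} on $(M,g,m)$, the following hold.
\begin{enumerate}[{\rm (i)}]
\item A cycle of codimension $k$ that does not bound has mass at least $P(0)$.
\item If a minimizing $(d+1)$-chain $T$ satisfies $\Ma(T)\ge F(a)$ with $a\in[0,L)$, then $\Ma(\partial T)\ge P(a)$.
\end{enumerate}
\end{corollary}

\begin{proof}
Both are contrapositives of Theorem \ref{th:main}, since $P$ and $F$ are strictly decreasing.
\end{proof}

Every subdomain of finite perimeter of a minimizing chain is again minimizing. By \eqref{eq:profile}, such subdomains obey the model isoperimetric inequality with parameters $(K_k,N-k+1)$, scaled by $\Theta$, up to mass $\Theta/2$. No bound on the intrinsic curvature of $T$ is involved.

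\begin{remark}\label{rm:CP}
The bound $\Ric_N\ge K$ alone does not suffice. For $k=2$ one computes $P(0)=K/(2\pi)$ for every $N$. The space $\mathbb{CP}^q$, $q\ge2$, with $1\le\sec\le4$ and constant weight has $\Ric_N=2q+2$ and Riemannian volume $\pi^q/q!$. A hyperplane does not bound, and its normalized mass is $q/\pi<(q+1)/\pi=P(0)$.
\end{remark}

\section{Rigidity for isoperimetric inequality in arbitrary codimension}

We now assume $N\in(-\infty,1)\cup\{\infty\}$, so that $L=\infty$ and $\MM^k$ is $\mathbb{H}^k$ or $\R^k$. We first describe the spaces on which equality occurs.

\begin{definition}[Model product]\label{df:model}
Let $(\Sigma,g_\Sigma,m_\Sigma)$ be a complete connected weighted manifold of dimension $d$ with $m_\Sigma(\Sigma)=1$, and let $\widetilde\Sigma$ be its universal cover. Let $y_0\in\MM^k$ with $\rho(y_0)=a$, and let $\pi_1(\Sigma)$ act on $\MM^k$ by isometries fixing $o$ and $y_0$. The \emph{model product} is $(\MM^k\times\widetilde\Sigma)/\pi_1(\Sigma)$ with
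\[
g=g_{\MM^k}+\cs(\rho)^2g_\Sigma,\qquad m=P(\rho)\vol_{\MM^k}\otimes\, m_\Sigma .
\]
The \emph{fiber} $\Sigma_a$ is the image of $\{y_0\}\times\widetilde\Sigma$. For $a>0$, the \emph{half-space} $T_a$ is the image of $I\times\widetilde\Sigma$, where $I$ is the ray from $y_0$ pointing away from $o$.
\end{definition}

For $N<1$ the warping function is $\cosh(\sqrt{K/(1-N)}\,\rho)$. For $N=\infty$ it is $1$, and the first factor is the Gaussian space. With integer coefficients, we regard $\Sigma_a$ and $T_a$ as chains when $\Sigma$ is oriented, with $\partial T_a=\Sigma_a$.

\begin{lemma}[Half-spaces]\label{lem:half}
In a model product with $a>0$ we have $\Ma(\Sigma_a)=P(a)$ and $\Fill(\Sigma_a)=F(a)$. The only filling of mass $F(a)$ is $T_a$.
\end{lemma}

\begin{proof}
If $m_\Sigma=e^{-\psi_\Sigma}\vol_{g_\Sigma}$, then $e^{-\psi}=P(\rho)\,\cs(\rho)^{-d}e^{-\psi_\Sigma}$. This gives $\Ma(\Sigma_a)=P(a)$ and $\Ma(T_a)=F(a)$.

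Let $\partial T=\Sigma_a$. For almost every $t>a$, the restriction of $T$ to $\{\rho<t\}$ has boundary $\Sigma_a+Z_t$, where $Z_t$ is the slice of $T$ at $\rho=t$. The projection $\mathrm{pr}:M\to\Sigma$ is proper on $\{\rho\le t\}$, and it annihilates $(d+1)$-chains. Hence $\mathrm{pr}_\#Z_t=-\Sigma$. On $\{\rho=t\}$, the projection multiplies weighted $d$-dimensional mass by at most $1/P(t)$. So $\Ma(Z_t)\ge P(t)$, and the coarea formula gives $\Ma(T)\ge\int_a^\infty\Ma(Z_t)\,dt\ge F(a)$.

If equality holds, then $T$ is supported in $\{\rho\ge a\}$ and almost all of its tangent planes contain $\nabla\rho$. The same is true of the cycle $T-T_a$. By the homotopy formula, this cycle is invariant under the flow of $\zeta(\rho)\nabla\rho$ for each $\zeta\in C_c^\infty((0,\infty))$. Such flows carry $\{\rho\ge a\}$ into $\{\rho\ge t\}$ for arbitrarily large $t$. Therefore $T=T_a$.
\end{proof}

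The Gaussian space $\R^k\times\R^d$ is a model product. So is the space $\mathbb{H}^n=\mathbb{H}^k\times_{\cs(\rho)}\mathbb{H}^d$ of Example \ref{ex:Ck}(c) after normalization, by the hyperbolic Pythagorean theorem. Thus Theorem \ref{th:main} is sharp for all $n$, $k$ and $a$. For $N=n$, the slicing argument with $a<t<L$ shows that it is sharp on the round sphere, which is the completion of $\MM^k\times_{\cs(\rho)}\mathbb{S}^d$. The threshold $P(0)$ is attained by $\mathbb{RP}^d\subset\mathbb{RP}^n$, which does not bound modulo $2$.

The main step toward rigidity is the equality case of Theorem \ref{th:mean}. No regularity of the varifold is assumed.

\begin{theorem}[Rigidity for the mass bound]\label{th:meanrigid}
Let $N\in(-\infty,1)\cup\{\infty\}$, and suppose that $\Ma(V)=P(a)$ in Theorem \ref{th:mean}. Then $(M,g,m)$ is a model product, $V$ is the fiber $\Sigma_a$ with multiplicity one, and $(\Sigma,g_\Sigma,m_\Sigma)$ satisfies $\Ric_{N-k}\ge K-k\kappa$.
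\end{theorem}

\begin{proof}
Equality in \eqref{eq:chain} shows that $\theta=1$ and $|H|=\lambda(a)$ almost everywhere. It also shows that $\tau(p,\nu)=\infty$ and $j_\nu=w_\nu\sn^{k-1}$ for almost all $(p,\nu)$. Call a unit speed geodesic $\gamma:[0,\infty)\to M$ an \emph{$S$-ray} if $r(\gamma(t))=t$ for all $t$. The normal exponential maps send null sets to null sets. So almost every point of $M$ lies on an $S$-ray along which the equality case of Lemma \ref{lem:1dim} holds. By taking limits, every point lies on some $S$-ray.

\medskip\noindent\emph{Step 1: $S$ is smooth.}
Put $f(t):=\int_0^t\sn$ and $u:=f(r)$. Since $f(t)$ is a smooth increasing function of $t^2$, the function $u$ is locally semiconcave on $M$. Let $x=\gamma(t)$ lie on an $S$-ray with $t>0$, and let $\delta$ be smaller than the injectivity radius near $x$. Then
\[
u\ge f\big(t+\delta-\dist(\gamma(t+\delta),\cdot)\big)
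\]
near $x$, with equality at $x$. At points of $S$, the constant $0$ supports $u$ from below. These supporting functions have locally uniformly bounded Hessians. Hence $u$ is also locally semiconvex, and $u\in C^{1,1}_{\mathrm{loc}}(M)$.

Near a typical point $\exp_p(t\nu)$ with $p\in S_i$, the velocities of the geodesics normal to $\Sigma_i$ form a $C^1$ vector field. It agrees with $\nabla r$ on a set of density one at that point. Thus $\Hess r=U$ on $(\nabla r)^\perp$ almost everywhere. By Lemma \ref{lem:1dim}, at almost every point $\Hess u$ has the eigenvalues
\begin{equation}\label{eq:eigen}
\cs(r)=1-\kappa u\quad(k\text{ times}),\qquad\frac{\langle\nabla\psi,\nabla u\rangle}{n-N}\quad(d\text{ times}).
\end{equation}
Taking the trace, we see that $u$ is a strong solution of
\[
\Delta u=k(1-\kappa u)+\frac{d}{n-N}\langle\nabla\psi,\nabla u\rangle
\]
on all of $M$. Hence $u$ is smooth, and \eqref{eq:eigen} holds everywhere.

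On $S=\{u=0\}$ we have $\nabla u=0$, and $\Hess u$ has rank $k$. By the implicit function theorem, $S$ is locally contained in a smooth connected $d$-dimensional submanifold $\Sigma'$. Extend $\theta$ by zero to $\Sigma'$. Since $H_V$ is normal, $\int_{\Sigma'}\theta\Div_{\Sigma'}X\,d\cH^d=0$ for all compactly supported tangent fields $X$. So $\theta$ is constant on $\Sigma'$, and locally $S=\Sigma'$.

By continuity, every geodesic normal to $S$ is an $S$-ray and satisfies \eqref{eq:eqcase}. Distinct $S$-rays do not meet outside $S$, and they carry no focal points. Therefore the normal exponential map of $S$ is a diffeomorphism onto $M$. In particular $S$ is connected.

\medskip\noindent\emph{Step 2: $H$ is parallel.}
Put $B:=H/(k-N)$. Letting $t\to0$ in \eqref{eq:eqcase}, we see that the tangential part of $\nabla_X\nu$ is $\langle B,\nu\rangle X$ for tangent $X$ and normal $\nu$. So $S$ is totally umbilic, with mean curvature vector $-d\cdot B$, and $(\nabla\psi)^\perp=H+d\cdot B$. The Riccati equation and \eqref{eq:eqcase} also give, for every unit normal vector $\nu$,
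\begin{equation}\label{eq:Jacobi}
R(\cdot,\nu)\nu=\kappa\,\mathrm{Id}\quad\text{on }\nu^\perp .
\end{equation}
The Codazzi equation and \eqref{eq:Jacobi} yield $\Ric_g(X,\nu)=-(d-1)\langle\nabla_X^\perp B,\nu\rangle$. Moreover,
\begin{align*}
\Hess\psi(X,\nu)&=\langle\nabla^\perp_X(H+d\cdot B),\nu\rangle-\langle B,\nu\rangle X\psi,\\
-\frac{(X\psi)(\nu\psi)}{N-n}&=\langle B,\nu\rangle X\psi .
\end{align*}
The quadratic form $\Ric_N-Kg$ is nonnegative and vanishes at $\nu$, so its mixed term at $(X,\nu)$ is zero. Adding the three expressions, we obtain
\[
0=\langle\nabla_X^\perp(H+B),\nu\rangle=\Big(1+\frac1{k-N}\Big)\langle\nabla_X^\perp H,\nu\rangle .
\]
Hence $\nabla^\perp H=0$.

\medskip\noindent\emph{Step 3: the normal bundle is flat.}
We may assume $k\ge2$. Fix a unit normal vector $\nu$. By \eqref{eq:eqcase} and \eqref{eq:Jacobi}, $\Ric_N(\nu,E)=K_k$ for \emph{every} $d$-dimensional $E\subset\nu^\perp$. Each such pair $(\nu,E)$ is thus a minimum point of $\Ric_N(\cdot,\cdot)$.

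Let $\nu,z,e$ be orthonormal. Since $d\le n-2$, there is a $(d-1)$-dimensional subspace $E_0$ orthogonal to all three. Apply the rotations of the $(\nu,z)$-plane to the two pairs $(\nu,E_0\oplus\R e)$ and $(\nu,E_0\oplus\R z)$. In both cases the derivative of $\Ric_N(\cdot,\cdot)$ vanishes. The difference of the two derivatives is $2\langle R(z,e)e,\nu\rangle$, which is therefore zero.

Let $R^0$ be $R$ minus the curvature tensor of constant curvature $\kappa$. Together with \eqref{eq:Jacobi}, we have shown that $\langle R^0(z,e)e,\nu\rangle=0$ for all vectors $z$ and $e$. So the trilinear form $\langle R^0(\cdot,\cdot)\cdot,\nu\rangle$ is alternating, and it vanishes by the first Bianchi identity. As $S$ is totally umbilic, the Ricci equation shows that $\nabla^\perp$ is flat.

\medskip\noindent\emph{Step 4: the splitting.}
Trivialize the normal bundle over the universal cover $\widetilde S$ by a parallel frame. Then $H$ is a constant vector, and it is fixed by the holonomy. Identify the normal space with $T_{y_0}\MM^k$ as in \eqref{eq:cos}, and hence with $\MM^k$ through $\exp_{y_0}$. The holonomy acts on $\MM^k$ by isometries fixing $y_0$ and $o$. The normal exponential map becomes a diffeomorphism $(\MM^k\times\widetilde S)/\pi_1(S)\to M$.

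By \eqref{eq:eqcase}, the Jacobi fields in the $\widetilde S$-directions are $\ell$ times parallel fields in $E_t$. Those in the angular directions are $\sn$ times parallel fields orthogonal to $E_t$. In view of \eqref{eq:cos} and $j_\nu=w_\nu\sn^{k-1}$, this means that
\[
g=g_{\MM^k}+\frac{\cs(\rho)^2}{\cs(a)^2}\,g|_S,\qquad m=\frac{P(\rho)}{P(a)}\vol_{\MM^k}\otimes\, m_V .
\]
This is the model product over $\Sigma:=S$, with $g_\Sigma:=\cs(a)^{-2}g|_S$ and $m_\Sigma:=m_V/P(a)$.

Finally, the fiber over $o$ is totally geodesic and carries the metric $g_\Sigma$. The mixed sectional curvatures along it equal $\kappa$, and $N-n=(N-k)-d$. Hence $\Ric_N(X)=\Ric^\Sigma_{N-k}(X)+k\kappa$ for its unit tangent vectors $X$, which gives the last assertion.
\end{proof}

We arrive at the second main theorem.

\begin{theorem}[Rigidity for the isoperimetric inequality]\label{th:rigid}
Let $K>0$, $N\in(-\infty,1)\cup\{\infty\}$ and $1\le k\le n-1$. Let $(M,g,m)$ satisfy $\mathrm{C}_k(K,N)$ and $m(M)=1$. Suppose that a cycle $Z$ of codimension $k$ satisfies $\Ma(Z)=P(a)$ and $\Fill(Z)=F(a)$ for some $a>0$. Then:
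\begin{enumerate}[{\rm (i)}]
\item $(M,g,m)$ is a model product, whose factor $\Sigma$ satisfies $\Ric_{N-k}\ge K-k\kappa$.
\item $Z$ is the fiber $\Sigma_a$ with multiplicity one, and the half-space $T_a$ is its unique filling of least mass.
\end{enumerate}
Conversely, the fiber of a model product attains equality.
\end{theorem}

\begin{proof}
Let $Z_t:=\varphi_{t\#}Z$. For small $|t|$, Theorem \ref{th:main} and (F2) give
\[
\Psi_0(\Ma(Z_t))-\Psi_0(\Ma(Z))\ge\Fill(Z_t)-\Fill(Z)\ge-|t|\int|X|\,dm_Z+o(t).
\]
As after \eqref{eq:var}, the varifold of $Z$ satisfies $|H|\le\lambda(a)$. Theorem \ref{th:meanrigid} gives (i), and shows that this varifold is $\Sigma_a$ with multiplicity one. With integer coefficients, $\partial Z=0$ implies by the constancy theorem that $Z$ defines an orientation of $\Sigma_a$. The remaining assertions are Lemma \ref{lem:half}.
\end{proof}

For $k=1$ the action on $\MM^1=\R$ fixes two points and is trivial. For $N<1$ we then obtain $\R\times_{\cosh(\sqrt{K/(1-N)}\,t)}\Sigma$ with $\Ric_{N-1}^\Sigma\ge K(2-N)/(1-N)$, which is the structure found in \cite{Mai} for $N<-1$. On $\R^n$ with $\Hess\psi\ge K$, equality in codimension $k$ means that $Z$ is an affine subspace and that $m$ has a Gaussian factor of covariance $K^{-1}\mathrm{Id}$ in the $k$ normal directions.

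\begin{remark}
We have not determined the equality case for $N=n$, nor whether the profile is optimal among smooth positive weights for $n<N<\infty$ and $k\ge2$. Theorem \ref{th:main} also gives no information on null-homologous cycles of mass greater than $P(0)$.
\end{remark}

\begin{appendices}
\section{Proof of Lemma \ref{lem:null}}

In Euclidean space the lemma follows from the Lusin property of the normal bundle proved by Santilli \cite{Sa}; compare \cite{Al}. We give a direct Riemannian proof, based on the maximum principle for varifolds (cf.\ \cite{Wh}).

Put $c:=\dist^2/2$ and $\phi:=\inf_{q\in S}c(q,\cdot)$. The function $\phi$ is locally semiconcave, so it has a Hessian in Alexandrov's sense on a set $D$ of full measure. By \cite[Proposition 4.1]{CMS}, the following hold for $x\in D$. The nearest point $p=\pi(x):=\exp_x(-\nabla\phi(x))$ is unique and is not a cut point of $x$. The map $\pi$ is differentiable at $x$ relative to $D$, and its differential is an invertible linear map composed with
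\[
Q:=\Hess_x\big(c(p,\cdot)-\phi\big)\ge0 .
\]

\medskip\noindent\emph{Step 1: the rank of $Q$ is at least $d$.}
Suppose that $\dim\ker Q\ge k+1$. Write $q=\exp_p\xi$ and $y=\exp_x\eta$. The mixed second derivative of $c$ at $(p,x)$ has the form $-\langle\xi,\mathcal{A}\eta\rangle$, where $\mathcal{A}$ is invertible. For $q\in S$ we have $c(q,y)\ge\phi(y)$, and Taylor expansion gives
\[
0\le c(q,x)-c(p,x)-\langle\xi,\mathcal{A}\eta\rangle+\tfrac12Q(\eta,\eta)+o(|\xi|^2+|\eta|^2).
\]
Let $\Pi$ be the orthogonal projection onto $\mathcal{A}(\ker Q)$, and choose $\eta=t\mathcal{A}^{-1}\Pi\xi$. We find that, for each $t>0$, the restriction to $S$ of the smooth function
\[
h(q):=c(q,x)-t|\Pi\xi|^2+|\xi|^2
\]
has a strict local minimum at $p$.

Every $d$-plane $E\subset T_pM$ contains a unit vector in the range of $\Pi$. Hence $\tr_E\Hess_p h\le C_0-2t$, where $C_0$ and $\nabla h(p)$ do not depend on $t$. Fix $t$ so large that
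\[
\Div_V\nabla h+\langle H_V,\nabla h\rangle<0
\]
almost everywhere in a small ball about $p$. Let $\zeta\ge0$ be smooth and non-increasing, positive at $h(p)$, and zero beyond $h(p)+\delta$. If the ball and $\delta$ are small, then $X:=\zeta(h)\nabla h$ vanishes on $S$ near the boundary of the ball. After a cutoff, it is admissible in the first variation formula, which gives
\[
0=\int\Big\{\zeta(h)\big(\Div_V\nabla h+\langle H_V,\nabla h\rangle\big)+\zeta'(h)|\nabla^Vh|^2\Big\}\,d\|V\|<0 .
\]
This is a contradiction.

\medskip\noindent\emph{Step 2: conclusion.}
We may assume that $A$ is Borel. The set $D$ is a countable union of measurable sets on which $\pi$ is Lipschitz (\cite[3.1.8]{Fe}). Suppose that $\pi^{-1}(A)$ has positive measure. By Step 1, it has a subset of positive measure on which, for suitable local coordinates, the map
\[
x\longmapsto\big(\pi^1(x),\dots,\pi^d(x),x^1,\dots,x^k\big)\in\R^n
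\]
is Lipschitz with nonvanishing approximate Jacobian. By the area formula, the image has positive measure. But the image lies in $A'\times\R^k$, where $A'\subset\R^d$ is a Lipschitz image of a subset of $A$ and hence a null set. This contradiction proves the lemma. \qed
\end{appendices}

\begin{thebibliography}{KWY}
\bibitem[Al]{Al} F.~Almgren, Optimal isoperimetric inequalities, Indiana Univ. Math. J. 35 (1986), 451--547.
\bibitem[BL]{BL} D.~Bakry and M.~Ledoux, L\'evy--Gromov's isoperimetric inequality for an infinite dimensional diffusion generator, Invent. Math. 123 (1996), 259--281.
\bibitem[Ba]{Ba} V.~Bayle, Propri\'et\'es de concavit\'e du profil isop\'erim\'etrique et applications, Ph.D. thesis, Institut Fourier, Grenoble, 2003.
\bibitem[Br]{Br} S.~Brendle, The isoperimetric inequality for a minimal submanifold in Euclidean space, J. Amer. Math. Soc. 34 (2021), 595--603.
\bibitem[CM]{CM} F.~Cavalletti and A.~Mondino, Sharp and rigid isoperimetric inequalities in metric-measure spaces with lower Ricci curvature bounds, Invent. Math. 208 (2017), 803--849.
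\bibitem[Ch]{Ch} Y.~K.~Chahine, Volume estimates for tubes around submanifolds using integral curvature bounds, arXiv:1810.01935.
\bibitem[CMS]{CMS} D.~Cordero-Erausquin, R.~J.~McCann and M.~Schmuckenschl\"ager, A Riemannian interpolation inequality \`a la Borell, Brascamp and Lieb, Invent. Math. 146 (2001), 219--257.
\bibitem[Fe]{Fe} H.~Federer, Geometric measure theory, Springer, 1969.
\bibitem[FF]{FF} H.~Federer and W.~H.~Fleming, Normal and integral currents, Ann. of Math. 72 (1960), 458--520.
\bibitem[Gr1]{Gr1} M.~Gromov, Paul L\'evy's isoperimetric inequality, Appendix C in Metric structures for Riemannian and non-Riemannian spaces, Birkh\"auser, 1999.
\bibitem[Gr2]{Gr2} M.~Gromov, Filling Riemannian manifolds, J. Differential Geom. 18 (1983), 1--147.
\bibitem[HK]{HK} E.~Heintze and H.~Karcher, A general comparison theorem with applications to volume estimates for submanifolds, Ann. Sci. \'Ecole Norm. Sup. 11 (1978), 451--470.
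\bibitem[KWY]{KWY} L.~Kennard, W.~Wylie and D.~Yeroshkin, The weighted connection and sectional curvature for manifolds with density, arXiv:1707.05376.
\bibitem[Kl]{Kl} B.~Klartag, Needle decompositions in Riemannian geometry, Mem. Amer. Math. Soc. 249 (2017), no.~1180.
\bibitem[KLR]{KLR} K.-K.~Kwong, J.~Lee and F.~Ricci, Jacobian estimates and geometric inequalities under intermediate Ricci curvature, arXiv:2609.13690.
\bibitem[LW]{LW} J.~Lee and G.~Wei, Fenchel--Willmore--Chen inequality under lower bounds on weighted intermediate Ricci curvature, arXiv:2608.01171.
\bibitem[Mai]{Mai} C.~H.~Mai, Rigidity for the isoperimetric inequality of negative effective dimension on weighted Riemannian manifolds, Geom. Dedicata 202 (2019), 213--232.
\bibitem[Me]{Me} U.~Menne, Second order rectifiability of integral varifolds of locally bounded first variation, J. Geom. Anal. 23 (2013), 709--763.
\bibitem[Mi]{Mi} E.~Milman, Beyond traditional curvature-dimension I: new model spaces for isoperimetric and concentration inequalities in negative dimension, Trans. Amer. Math. Soc. 369 (2017), 3605--3637.
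\bibitem[Mo]{Mo} F.~Morgan, Geometric measure theory: a beginner's guide, 5th ed., Academic Press, 2016.
\bibitem[PY]{PY} S.~Pan and C.~Yi, A comparison theorem with applications to sharp geometric inequalities for submanifolds, arXiv:2605.06074.
\bibitem[Sa]{Sa} M.~Santilli, Normal bundle and Almgren's geometric inequality for integral varifolds of bounded mean curvature, Bull. Math. Sci. 10 (2020), 2050008.
\bibitem[Sc]{Sc} F.~Schulze, Optimal isoperimetric inequalities for surfaces in any codimension in Cartan--Hadamard manifolds, arXiv:1802.00226.
\bibitem[Si]{Si} L.~Simon, Lectures on geometric measure theory, Australian National University, 1983.
\bibitem[Wh]{Wh} B.~White, Controlling area blow-up in minimal or bounded mean curvature varieties, J. Differential Geom. 102 (2016), 501--535.
\end{thebibliography}

\end{document}
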